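\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\irr}{\mathrm{irr}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Shafarevich morphisms and differential Galois groups]{Shafarevich morphisms of irregular connections and differential Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every algebraic flat connection on a smooth quasi-projective complex variety is shown to have a Shafarevich morphism, contracting exactly the subvarieties on which its differential Galois group is finite. The corresponding holomorphic convexity theorem for covering spaces is also proved. Both results were known for connections with regular singularities, by work of Bakker, Brunebarbe and Tsimerman.
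\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Shafarevich asked whether the universal cover of a smooth projective variety is holomorphically convex, i.e.\ whether it maps properly to a Stein space. When it is, the variety has a morphism contracting precisely the subvarieties whose fundamental group has finite image. Campana and Koll\'ar \cite{Cam,Kol} constructed this contraction as a rational map. Counterexamples to the unrestricted question have recently been announced \cite{OAI}, but the answer is positive for linear fundamental groups \cite{Eys,EKPR}. The linear theory has since been extended to quasi-projective varieties: first by Brunebarbe \cite{Bru} and Deng--Yamanoi \cite{DY} for semisimple local systems, and then by Bakker--Brunebarbe--Tsimerman \cite{BBT} in general. See \cite{Bak,Deng} for surveys.

We begin with the known statement. Throughout, $X$ is a smooth connected quasi-projective variety over $\C$. An \emph{arc} in $X$ is a germ of a holomorphic map from a punctured disc to $X$ which is meromorphic at the puncture. It is an \emph{arc at infinity} if it has no limit in $X$. Write $\wt X_N\to X$ for the smallest connected covering on which all complex local systems of rank $N$ become trivial.

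\begin{thm}[\cite{BBT}]\label{t:known}
Let $L$ be a local system of rank $r$ on $X$. There is a morphism from $X$ to an algebraic space contracting exactly the subvarieties on which $L$ has finite monodromy. If the monodromy of $L$ around every arc at infinity has infinite order, then $\wt X_N$ is holomorphically convex for all $N\ge r$.
\end{thm}

By Deligne's Riemann--Hilbert correspondence \cite{Del70} this is a theorem about algebraic connections with regular singularities, whose differential Galois group is the Zariski closure of the monodromy group. The problem solved here is to remove the regularity hypothesis.

Monodromy is then no longer enough. The connection $d+d(xy)$ on $\C^2$ has trivial monodromy, but its Galois group on a curve is finite only when $xy$ is constant on that curve. On a curve, Ramis' density theorem supplies the missing generators of the Galois group from the exponential factors and Stokes data at the punctures (see \cite[Ch.~8]{vdPS}). These data are local at infinity and vary with the curve, so the task is to show that the curves on which they disappear are those contracted by a single morphism. The translation is as follows:
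\begin{align*}
\text{local system}\ &\rightsquigarrow\ \text{algebraic connection}\\
\text{monodromy group}\ &\rightsquigarrow\ \text{differential Galois group}\\
\text{infinite local monodromy}\ &\rightsquigarrow\ \text{infinite local Galois group.}
\end{align*}

\subsection{Summary of main results}

A \emph{connection} $V$ on $X$ will mean an algebraic vector bundle with an integrable algebraic connection. Nothing is assumed about its singularities at infinity. Its differential Galois group $\Gal(V)$ is the Tannaka group of the tensor category it generates. This group is reductive (possibly disconnected) if and only if $V$ is semisimple.

Say that $V$ is \emph{regular along} an arc $\gamma$ if $\gamma^*V$ has a regular singularity at the puncture. Say that $V$ is \emph{finite along} $\gamma$ if moreover the monodromy of $\gamma^*V$ has finite order; equivalently, the local Galois group is finite. Adapting the terminology of \cite{BBT}, call $V$ \emph{nonextendable} if it is not finite along any arc at infinity. Call $V$ \emph{large} if $\Gal(g^*V)$ is infinite for every nonconstant morphism $g$ from a smooth connected curve to $X$.

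The first result says that regularity is governed by a morphism.

\begin{thm}\label{t:reg}
For any connection $V$ on $X$ there is a morphism $\tau:X\to T$, to a quasi-projective variety containing no complete curve, with the following properties.
\begin{enumerate}
\item $V$ is regular along an arc $\gamma$ if and only if $\tau\circ\gamma$ has a limit in $T$.
\item If $g:Z\to X$ is a morphism from a smooth connected variety, then $g^*V$ has regular singularities if and only if $\tau\circ g$ is constant.
\end{enumerate}
\end{thm}

From this we obtain the Shafarevich morphism.

\begin{thm}\label{t:sh}
For any connection $V$ on $X$ there is a dominant morphism $\sh_V:X\to\Sh_V(X)$ to a normal algebraic space, with connected general fibres, such that the following are equivalent for every morphism $g:Z\to X$ from a smooth connected variety:
\begin{itemize}
\item $\sh_V\circ g$ is constant,
\item $\Gal(g^*V)$ is finite.
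\end{itemize}
The morphism $\sh_V$ is proper if and only if $V$ is nonextendable. In that case it is the unique proper morphism with these properties, and $\Sh_V(X)$ is quasi-projective if $\Gal(V)$ is reductive.
\end{thm}

The last assertion does not require the monodromy of $V$ to be semisimple. As for local systems, nonextendability can always be achieved by passing to a finite \'etale cover and a partial compactification (Prop.~\ref{p:extend}).

The second half of Thm.~\ref{t:known} generalises as well.

\begin{thm}\label{t:convex}
Suppose $X$ carries a nonextendable connection $V$ of rank $r$. Then $\wt X_N$ is holomorphically convex for all $N\ge r$. If $V$ is also large, then $\wt X_N$ is Stein.
\end{thm}

Coverings of Stein manifolds are Stein, so this gives:

\begin{cor}
Suppose $X$ carries a nonextendable connection $V$. If $\pi_1(X)$ has a faithful finite-dimensional complex representation, then the universal cover of $X$ is holomorphically convex. If $V$ is large then the universal cover is Stein, with no hypothesis on $\pi_1(X)$.
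\end{cor}

These statements apply even when every local system on $X$ extends to a smooth compactification, so that the fundamental group does not detect the boundary at all.

\subsection{Layout of the article}

Sections \ref{s:forms} and \ref{s:criterion} prove two results in which no connection appears. The first turns the poles of closed one-forms into a morphism (Prop.~\ref{p:forms}), and the second is a criterion for holomorphic convexity (Prop.~\ref{p:stein}).

Section \ref{s:conn} applies the first to the eigenvalues of the Higgs field of a wild harmonic bundle, proving Theorems \ref{t:reg} and \ref{t:sh}.

Section \ref{s:cover} applies the second to prove Thm.~\ref{t:convex}. A flat section of $V$ grows exponentially only in some directions at an irregular singularity. The main point is that multiplying the Higgs field by the fourth roots of unity gives four connections whose flat sections together grow in every direction.

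\subsection{Relation to earlier work}

Two deep inputs are quoted rather than reproved: the results of \cite{BBT} on local systems, and Mochizuki's theory of wild harmonic bundles \cite{Moc11}. They are stated in \S\ref{s:conn} in the form used here.

Mapping a spectral cover to an Albanese variety is the method of Katzarkov and Zuo \cite{Kat,Zuo} (see also \cite{Eys}), where it is applied to non-archimedean representations. That closed one-forms with arbitrary poles come from commutative algebraic groups is due to Faltings--W\"ustholz \cite{FW}. Mochizuki \cite{Moc26} uses the spectral cover of the Higgs field to record the irregularity of a connection. A numerical relative of Thm.~\ref{t:reg} is Kedlaya's theorem \cite{Ked} that the irregularity b-divisor is nef.

Building exhaustion functions from harmonic metrics is the strategy of \cite{Eys,EKPR,BBT}. Criteria for Steinness tested on subvarieties go back to Mok, as explained in \cite{BBT}. The circle of flat connections of a harmonic bundle was related to Shafarevich morphisms of projective varieties by Daniel \cite{Dan}.

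\section{Closed one-forms with poles}\label{s:forms}

Varieties and algebraic spaces are separated and of finite type over $\C$. An arc is the same as a point with values in the field $K=\C(\!\{w\}\!)$ of convergent Laurent series. It has a limit if it comes from a $\C\{w\}$-point. To \emph{ramify} an arc is to replace $w$ by $w^e$ for some $e\ge1$. This does not affect whether it has a limit, nor whether a connection is regular or finite along it.

Two standard facts will be used often. First, arcs lift along surjective morphisms after ramification, by Puiseux's theorem. Second, a morphism $f:Y\to S$ from a variety is proper if and only if every arc $\gamma$ such that $f\circ\gamma$ has a limit has a limit itself. Here it is enough to test arcs in a given dense open subset of $Y$, as one sees by choosing curves in the closure of the graph of $f$ in $\ov Y\times S$, for a compactification $\ov Y$.

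\begin{prop}\label{p:forms}
Let $\eta_1,\dots,\eta_r$ be closed regular algebraic one-forms on a smooth connected quasi-projective variety $Y$. There is a morphism $\alpha:Y\to Q$, to a connected commutative algebraic group containing no complete curve, such that the following are equivalent for each arc $\gamma$ in $Y$:
\begin{itemize}
\item $\alpha\circ\gamma$ has a limit in $Q$,
\item every $\gamma^*\eta_j$ has at most a simple pole.
\end{itemize}
\end{prop}

\begin{proof}
Choose a smooth projective compactification $\ov Y$ with simple normal crossing boundary. By \cite[\S3.2]{Del71} global logarithmic one-forms are closed, and their classes span $H^1(Y,\C)$ modulo $H^1(\ov Y,\C)$. A logarithmic form has at most a simple pole on any arc. After subtracting such forms we may therefore assume that each class $[\eta_j]$ lies in $H^1(\ov Y,\C)=H^1(B,\C)$, where $B$ is the Albanese variety of $\ov Y$.

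Let $0\to W\to B^\natural\to B\to0$ be the universal vector extension. The invariant one-forms on $B^\natural$ map isomorphically onto $H^1(B^\natural,\C)=H^1(B,\C)$, see \cite{MM}. Let $\omega_j$ be the invariant form with class $[\eta_j]$. On the $W$-torsor $Y^\natural=Y\times_BB^\natural$ the closed form $\eta_j-\omega_j$ has class zero. By the algebraic de Rham theorem it equals $df_j$ for a regular function $f_j$ on $Y^\natural$. Since $\eta_j$ vanishes on the $W$-orbits,
\[
f_j(y+v)=f_j(y)-\omega_j(v)\qquad(v\in W).
\]
Consequently the map $(\mathrm{pr},f_1,\dots,f_r):Y^\natural\to B^\natural\times\C^r$ descends to a morphism
\[
a:Y\longrightarrow A:=(B^\natural\times\C^r)\big/\{(v,-\omega_1(v),\dots,-\omega_r(v)):v\in W\}.
\]
The group $A$ is an extension of $B$ by $\C^r$. If $x_j$ are the coordinates on $\C^r$, then $\omega_j+dx_j$ descends to an invariant form $\xi_j$ on $A$, and $a^*\xi_j=\eta_j$.

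Let $\gamma$ be an arc in $Y$. Its image in $B$ has a limit, so it lifts to a $\C\{w\}$-point $\beta$ of $A$. Then $a\circ\gamma=\beta+(v_1,\dots,v_r)$ with $v_j\in K$, and
\[
\gamma^*\eta_j=\beta^*\xi_j+dv_j .
\]
The first term is holomorphic, and $dv_j$ has a pole of order at least two unless $v_j$ is holomorphic. So all the $\gamma^*\eta_j$ have at most simple poles exactly when $a\circ\gamma$ has a limit in $A$.

Finally let $A_0\subset A$ be the largest abelian subvariety, put $Q=A/A_0$, and let $\alpha$ be induced by $a$. As $A\to Q$ is proper, $\alpha\circ\gamma$ has a limit if and only if $a\circ\gamma$ does. A complete curve in $Q$ would, after translation, generate a nonzero abelian subvariety. Its preimage in $A$ would be an abelian subvariety larger than $A_0$, which is impossible.
\end{proof}

\section{A criterion for holomorphic convexity}\label{s:criterion}

We identify the real tangent bundle of a complex manifold with its holomorphic tangent bundle, and abbreviate plurisubharmonic to psh.

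\begin{prop}\label{p:stein}
Let $M$ be a connected complex manifold. Let $q:M\to W$ be a proper holomorphic surjection with connected fibres onto a reduced complex space, which contracts every compact connected analytic subset of $M$. Suppose given a smooth map $F:M\to\R^m$, a smooth function $P$ on $\R^m$, and a holomorphic bundle map $\Theta$ from $TM$ to a holomorphic vector bundle, such that:
\begin{enumerate}
\item $\varphi=P\circ F$ is a psh exhaustion function,
\item at every point, $\ker dF$, $\ker\Theta$ and the null space of the Levi form of $\varphi$ coincide.
\end{enumerate}
Then $W$ is Stein, and so $M$ is holomorphically convex.
\end{prop}

Note first that $F$ is proper, since $\varphi$ is. By the maximum principle $\varphi$ is constant on each fibre of $q$. By (2), $dF$ then vanishes along the smooth part of the reduced fibre, so $F$ is constant on the fibre too. Thus $F$ and $\varphi$ descend to continuous maps on $W$, denoted by the same letters.

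A holomorphic disc in $W$ lifts locally to $M$ after ramification, so $\varphi$ is subharmonic on it. By \cite[Thm.~5.3.1]{FN}, $\varphi$ is a psh exhaustion function on $W$.

\begin{lem}\label{l:generic}
Let $Z\subset W$ be an irreducible closed analytic subset of dimension $d>0$. Outside a nowhere dense closed analytic subset, $Z$ is smooth and $\varphi|_Z$ is smooth and strictly psh.
\end{lem}

\begin{proof}
Let $Z'$ be a resolution of an irreducible component of $q^{-1}(Z)$ that maps onto $Z$, and let $f:Z'\to Z$ be the resulting proper surjection. The pullbacks $F',\Theta',\varphi'$ to $Z'$ still satisfy (2), and $F'$ is proper. Let $k$ be the maximal rank of $\Theta'$, and let $\Delta\subsetneq Z'$ be the analytic subset where the rank is smaller. Outside $\Delta$ the map $F'$ has constant real rank $2k$. Its fibres there have complex tangent spaces, so they are complex submanifolds of codimension $k$.

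Let $Z^\circ$ be the set of smooth points of $Z$ over which $f$ is a submersion. Its complement is analytic and nowhere dense, by the theorems of Remmert and Sard. The maps $F$ and $\varphi$ are smooth on $Z^\circ$, and $F'=F\circ f$. Hence $k\le d$.

We claim that $k=d$. If $k=0$ then $F'$ is constant, so $Z'$ is compact and $Z$ is a point. Thus $k\ge1$. On $\Delta$ the rank of $dF'$ is at most $2k-2$, so $F'(\Delta)$ has Hausdorff dimension at most $2k-2$ by the Sard--Federer theorem \cite[3.4.3]{Fed}. On the other hand the image under $F'$ of the nonempty open set $f^{-1}(Z^\circ)\setminus\Delta$ contains a submanifold of dimension $2k$. So there is a point $x\in f^{-1}(Z^\circ)$ with $F'(x)\notin F'(\Delta)$.

The connected component through $x$ of the fibre of $F'$ is then a \emph{compact} complex submanifold of codimension $k$. Its image in $M$ is contracted by $q$. It therefore lies in the fibre of $f$ through $x$, which has codimension $d$. This gives $k\ge d$, as claimed.

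Over $Z^\circ$ the rank of $dF'$ is constant along the fibres of $f$. Hence some fibre misses $\Delta$, and $f(\Delta)$ is a proper analytic subset of $Z$. Over $Z^\circ\setminus f(\Delta)$ the Levi form of $\varphi'=\varphi\circ f$ has rank $d$, so that of $\varphi|_Z$ is positive definite.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:stein}]
We show by induction on dimension that every closed analytic subset $Z\subset W$ is Stein. This is clear in dimension zero. Otherwise, applying Lemma \ref{l:generic} to the components of $Z$ gives a closed analytic subset $Z_1\subset Z$ of smaller dimension, outside which $Z$ is smooth and $\varphi$ is smooth and strictly psh.

By induction $Z_1$ is Stein. By Siu's theorem \cite{Siu} it has a Stein neighbourhood $O$ in $Z$, which carries a smooth strictly psh function $v$. Choose a smooth function $\chi$ on $Z$, supported in $O$ and equal to $1$ on an open neighbourhood $O_1$ of $Z_1$. For a smooth convex increasing function $\lambda$ put
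\[
\psi=\chi v+\lambda\circ\varphi .
\]
This is strictly psh on $O_1$. Each set $\{\varphi\le c\}\cap(Z\setminus O_1)$ is a compact subset of $Z\setminus Z_1$. So if $\lambda$ and $\lambda'$ are chosen large enough, $\psi$ is strictly psh near $Z\setminus O_1$ as well, and $\psi\ge\varphi$ on $Z$. Then $\psi$ is a continuous strictly psh exhaustion function, and $Z$ is Stein by Narasimhan's theorem \cite{Nar,FN}.
\end{proof}

\section{Application to irregular connections}\label{s:conn}

Fix a connection $V$ of rank $r$ on $X$.

\subsection{Wild harmonic bundles}\label{ss:wild}

A harmonic bundle on $X$ consists of a holomorphic vector bundle $E$, a holomorphic $\End(E)$-valued one-form $\theta$ with $\theta\wedge\theta=0$, and a Hermitian metric $h$ such that $\nabla^h+\theta+\theta^\dagger$ is flat. Here $\nabla^h=\partial_E+\ov\partial_E$ is the Chern connection and $\theta^\dagger$ is the adjoint of $\theta$. It follows that $\partial_E\theta=0$ and that
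\[
\nabla_t=\nabla^h+t\theta+\bar t\theta^\dagger
\]
is flat whenever $|t|=1$.

Let $\ov X$ be a smooth projective compactification of $X$ with simple normal crossing boundary $D$. Suppose the harmonic bundle is \emph{good wild} on $(\ov X,D)$, in the sense of \cite[\S7.1]{Moc11}. Each $p\in D$ then has a polydisc neighbourhood $U$ with a Kummer cover $U'\to U$, on which the preimage of $D$ is $\{z_1\cdots z_\ell=0\}$, such that on the complement of this divisor
\begin{equation}\label{e:decomp}
(E,\theta)=\bigoplus_{a\in I_p}(E_a,\theta_a),\qquad
\theta_a=da+\sum_{i\le\ell}A_{a,i}\frac{dz_i}{z_i}+\sum_{i>\ell}A_{a,i}\,dz_i .
\end{equation}
The characteristic polynomials of the $A_{a,i}$ extend holomorphically to $U'$. The set $I_p$ of \emph{irregular values} is finite, and each nonzero $a\in I_p$ has the form
\begin{equation}\label{e:monomial}
a=z_1^{-m_1}\cdots z_\ell^{-m_\ell}\cdot(\text{unit}),\qquad m_i\ge0\text{ not all zero}.
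\end{equation}
Good wildness is preserved by pullback to a finite \'etale cover of $X$, taken with any normal crossing compactification mapping to $\ov X$. We use the following results of Mochizuki.

\begin{thm}[\cite{Moc11}]\label{t:moc}
\leavevmode
\begin{enumerate}
\item For a good wild harmonic bundle and $|t|=1$, the $\nabla_t^{0,1}$-holomorphic sections of moderate growth with respect to $h$ form a meromorphic flat bundle $V_t$ on $(\ov X,D)$. It has a good formal structure, with irregular values $2ta$ $(a\in I_p)$ at $p$. In a local meromorphic frame of $V_t$ the matrix of $h$ and its inverse have moderate growth.
\item For a suitable choice of $\ov X$, the semisimplification of $V$ is isomorphic to $V_1$ for some good wild harmonic bundle, such that the eigenvalues of $A_{a,i}$ on $\{z_i=0\}$ are purely imaginary for all $i\le\ell$.
\end{enumerate}
\end{thm}

See \S7.4 and Ch.~21 of \cite{Moc11} for (1), and \S16.2 for (2). Part (1) means in particular that the formal completion of $V_t$ at the origin of $U'$ is a direct sum over $a\in I_p$ of logarithmic connections twisted by $d+2t\,da$. From now on we fix $\ov X$ and a harmonic bundle as in (2).

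\begin{lem}\label{l:arc}
$V$ is regular along an arc $\gamma$ if and only if, after ramification, all eigenvalues of $\gamma^*\theta$ have at most simple poles. There is a union $D_\irr$ of components of $D$, given locally by the poles of the irregular values, such that $V$ is irregular along $\gamma$ exactly when the limit of $\gamma$ in $\ov X$ lies in $D_\irr$.
\end{lem}

\begin{proof}
Regularity is stable under subquotients and extensions, so we may replace $V$ by $V_1$. We may assume that $\gamma$ tends to a point $p\in D$ and lifts to $U'$. The $A_{a,i}$ commute and have bounded eigenvalues. So by \eqref{e:decomp} the eigenvalues of $\gamma^*\theta$ are the forms $d(a\circ\gamma)$, up to forms with at most simple poles. By Thm.~\ref{t:moc}(1) the exponential factors of $\gamma^*V_1$ are the polar parts of the functions $2a\circ\gamma$. Both conditions therefore say that no $a\circ\gamma$ has a pole.

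This description of the eigenvalues holds for arcs tending to any point of $U\cap D$. Together with \eqref{e:monomial} it gives the second assertion.
\end{proof}

The second assertion holds in the same way for a finite \'etale cover of $X$, with a normal crossing compactification mapping to $\ov X$.

\subsection{Contracting the regular subvarieties}

\begin{lem}\label{l:spectral}
There are a finite Galois cover $X'\to X$ (possibly ramified) with $X'$ normal and connected, a projective resolution $X''\to X'$, and closed regular one-forms $\eta_1,\dots,\eta_r$ on $X''$, such that the pullback of $\theta$ to $X''$ has characteristic polynomial $\prod_j(y-\eta_j)$.
\end{lem}

\begin{proof}
The coefficients of $\det(y-\theta)$ are holomorphic symmetric differentials on $X$. They are meromorphic along $D$ by \eqref{e:decomp}, hence algebraic. Since $\theta\wedge\theta=0$, this polynomial is a product of linear factors at every closed point. That is a closed condition, so it also splits over a finite Galois extension of $\C(X)$. Let $X'$ be the normalisation of $X$ in this extension. The coefficients of the roots, in a local frame of $\Omega^1_X$, are integral over $\cO_X$ and so are regular on $X'$. Thus the roots define regular one-forms $\eta_j$ on any resolution $X''$.

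Closedness can be checked on the dense open set where $X''\to X$ is \'etale and the distinct $\eta_j$ are pointwise distinct. There, let $\pi$ be the projector onto the generalised eigenspace of $\eta_j$, of rank $k$. Then $k\eta_j=\operatorname{tr}(\pi\theta)$, so
\[
k\,d\eta_j=\operatorname{tr}(\partial_E\pi\wedge\theta)+\operatorname{tr}(\pi\,\partial_E\theta).
\]
The second term is zero. So is the first, because $\partial_E\pi$ is off-diagonal with respect to $\pi$ while $\theta$ commutes with $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:reg}]
Apply Prop.~\ref{p:forms} to the forms $\eta_j$, obtaining $\alpha:X''\to Q$. The fibres of $X''\to X'$ are connected and projective, and $Q$ has no complete curve. So $\alpha$ factors through a morphism $\alpha':X'\to Q$.

Let $G$ be the Galois group of $X'\to X$, and write $Q^G$ for the product of copies of $Q$ indexed by $G$. The map $x\mapsto(\alpha'(\delta x))_{\delta\in G}$ is equivariant when $G$ permutes the factors, so it induces
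\[
\tau:X=X'/G\longrightarrow T:=Q^G/G .
\]
The variety $T$ is quasi-projective and has no complete curve, since both are true of $Q^G$.

Let $\gamma$ be an arc in $X$. After ramification it lifts to an arc $\gamma'$ in $X'$, and each $\delta\gamma'$ lifts to an arc $\gamma_\delta$ in $X''$. Since $Q^G\to T$ is finite, $\tau\circ\gamma$ has a limit if and only if all the $\alpha\circ\gamma_\delta$ do. By Prop.~\ref{p:forms} this means that all the $\gamma_\delta^*\eta_j$ have at most simple poles. For each $\delta$ these forms are the eigenvalues of $\gamma^*\theta$, so Lemma \ref{l:arc} gives (1).

By the curve criterion \cite[II.4]{Del70}, $g^*V$ has regular singularities if and only if it is regular along every arc in $Z$. If $\tau\circ g$ is constant this holds by (1). Conversely, suppose it holds, and let $C\to Z$ be a morphism from a smooth connected curve. By (1) the composite $C\to T$ extends to the completion of $C$, so it is constant. Hence $\tau\circ g$ is constant.
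\end{proof}

\subsection{The contribution of the monodromy}

Call a local system \emph{maximal} if its monodromy around each arc at infinity has infinite order. It is then nonextendable in the sense of \cite{BBT}. Here are the statements we need from that paper.

\begin{thm}[{\cite[Theorems 1.2 and 1.3]{BBT}}]\label{t:bbt}
Let $Y$ be a smooth connected variety.
\begin{enumerate}
\item For a maximal local system $L$ on $Y$ there is a proper morphism $s:Y\to S$ to an algebraic space such that, for any $g:Z\to Y$ with $Z$ smooth and connected, $s\circ g$ is constant if and only if $g^*L$ has finite monodromy. If $L$ is semisimple then $S$ is quasi-projective.
\item If $\Sigma$ is a nonextendable absolute Hodge set of local systems on $Y$, then the smallest covering of $Y$ trivialising all members of $\Sigma$ is holomorphically convex.
\end{enumerate}
\end{thm}

In (1), $S$ is the coarse space of the stack constructed in \cite{BBT}. We need only the following properties of absolute Hodge sets, listed after \cite[Thm.~1.2]{BBT}. The set of all local systems of a given rank is absolute Hodge. The property is preserved by inverse images under pullback along any morphism, and by images under pullback along dominant morphisms.

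\begin{lem}\label{l:plus}
Let $L$ be a local system on $X$. There are a finite \'etale Galois cover $X_1\to X$, dominated by the smallest covering trivialising $L$, and open embeddings $X_1\subset X^+\subset\ov X_1$ with the following properties. The variety $\ov X_1$ is smooth and projective, it maps to $\ov X$, and $\ov X_1\setminus X_1$ is a simple normal crossing divisor. The pullback of $L$ extends to a maximal local system on $X^+$.
\end{lem}

\begin{proof}
By Selberg's lemma the monodromy group of $L$ has a torsion-free normal subgroup of finite index, and this defines $X_1$. By \cite[Prop.~3.5]{Bru} the pullback of $L$ has a maximal extension to a smooth partial compactification $X_0^+$ of $X_1$. By resolution of singularities, choose $\ov X_1$ mapping both to $\ov X$ and to a compactification of $X_0^+$. Let $X^+$ be the preimage of $X_0^+$. Maximality is preserved because $X^+\to X_0^+$ is proper.
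\end{proof}

\begin{lem}\label{l:sigma}
For any local system $L$ on $X$ there is a morphism $\sigma_L:X\to S_L$ to an algebraic space, quasi-projective if $L$ is semisimple, such that:
\begin{enumerate}
\item the monodromy of $L$ around an arc $\gamma$ has finite order if and only if $\sigma_L\circ\gamma$ has a limit,
\item for $g:Z\to X$ with $Z$ smooth and connected, $g^*L$ has finite monodromy if and only if $\sigma_L\circ g$ is constant.
\end{enumerate}
\end{lem}

\begin{proof}
Take $X_1\subset X^+$ from Lemma \ref{l:plus} and $s:X^+\to S$ from Thm.~\ref{t:bbt}(1). By maximality, an arc in $X_1$ has monodromy of finite order exactly when it has a limit in $X^+$. Since $s$ is proper, $s|_{X_1}$ has both properties for the pullback of $L$.

Let $G$ be the Galois group of $X_1\to X$. As in the previous subsection, $x\mapsto(s(\delta x))_{\delta\in G}$ induces a morphism $\sigma_L:X\to S^G/G$. It inherits both properties, because finiteness of monodromy can be tested on finite covers. Finally, semisimplicity of $L$ passes to $X_1$ and $X^+$.
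\end{proof}

\subsection{The Shafarevich morphism}

\begin{proof}[Proof of Theorem \ref{t:sh}]
Let $L$ be the local system of flat sections of $V$, and let $Y$ be the closure of the image of $(\sigma_L,\tau):X\to S_L\times T$. Define $\Sh_V(X)$ to be the normalisation of $Y$ in the algebraic closure of $\C(Y)$ in $\C(X)$. It is finite over $Y$. Since $X$ is normal we obtain a dominant morphism $\sh_V:X\to\Sh_V(X)$ with connected general fibres.

The group $\Gal(g^*V)$ is finite if and only if $g^*V$ has regular singularities and finite monodromy. Indeed, a connection with finite Galois group becomes trivial on a finite \'etale cover. Conversely, for regular singularities the Galois group is the Zariski closure of the monodromy group. The stated equivalence now follows from Thm.~\ref{t:reg}(2) and Lemma \ref{l:sigma}(2).

By Thm.~\ref{t:reg}(1) and Lemma \ref{l:sigma}(1), for every arc $\gamma$ in $X$
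\begin{equation}\label{e:limit}
\sh_V\circ\gamma\ \text{has a limit}\quad\Longleftrightarrow\quad V\text{ is finite along }\gamma .
\end{equation}
So $\sh_V$ is proper if and only if $V$ is nonextendable. It is then surjective with connected fibres, and such a morphism onto a normal space is determined by the curves it contracts. This gives uniqueness.

Suppose finally that $V$ is nonextendable and semisimple, so that $V=V_1$. Let $L'$ be the semisimplification of $L$, and consider $f=(\sigma_{L'},\tau):X\to S_{L'}\times T$, whose target is quasi-projective. We claim that $f$ and $\sh_V$ contract the same curves.

Let $g:C\to X$ be a morphism from a smooth connected curve. If $g^*L$ has finite monodromy then so does $g^*L'$, which gives one direction. Conversely suppose $f\circ g$ is constant. Then $g^*V$ is regular, so by Lemma \ref{l:arc} the eigenvalues of $g^*\theta$ have at most simple poles at the punctures. Their residues are rational linear combinations of eigenvalues of the $A_{a,i}$ with $i\le\ell$, so they are purely imaginary by Thm.~\ref{t:moc}(2). Thus the harmonic bundle on $C$ is tame and purely imaginary, and such harmonic bundles have semisimple monodromy \cite{Sim,Moc07}. Hence $g^*L$ is the semisimplification of $g^*L'$, and so has finite monodromy. This proves the claim.

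It follows that $f$ factors through a quasi-finite morphism $\Sh_V(X)\to S_{L'}\times T$. By Zariski's main theorem $\Sh_V(X)$ is quasi-projective.
\end{proof}

\begin{prop}\label{p:extend}
There are a finite \'etale cover $X_1\to X$ and a smooth quasi-projective variety $X_2$, containing $X_1$ as a dense open subset, such that the pullback of $V$ extends to a nonextendable connection on $X_2$.
\end{prop}

\begin{proof}
Apply Lemma \ref{l:plus} to the monodromy of $V$, and put $X_2=X^+\setminus D_\irr$, where $D_\irr$ is now formed in $\ov X_1$. Along the divisor $X_2\setminus X_1$ the connection is regular with trivial local monodromy. Its canonical logarithmic extension (\cite[II.5]{Del70}, \cite[I.4]{AB}) thus has zero residues, and is a connection on $X_2$.

An arc in $X_1$ with no limit in $X_2$ either has no limit in $X^+$ or tends to $D_\irr$. In both cases $V$ is not finite along it. By \eqref{e:limit}, tested on the dense open subset $X_1$, the Shafarevich morphism of $X_2$ is proper. So the extended connection is nonextendable.
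\end{proof}

\section{Holomorphic convexity of coverings}\label{s:cover}

In this section $V$ is nonextendable and $N\ge r$. We will verify the hypotheses of Prop.~\ref{p:stein} for $M=\wt X_N$. All local systems of rank at most $N$ on $X$ become trivial on $M$. In particular this applies to those of $V$ and of the flat connections $\nabla_t$.

\subsection{The proper map}

The variety $\Hom(\pi_1(X),\GL_N(\C))$ has finitely many irreducible components, and $\pi_1(X)$ is countable. Choose a very general point in each component, and let $L$ be the direct sum of the corresponding local systems. Then $M$ is the smallest covering trivialising $L$. Take $X_1\subset X^+\subset\ov X_1$ as in Lemma \ref{l:plus} for this $L$. Every local system of rank at most $N$ on $X$ factors through the monodromy group of $L$, so its pullback to $X_1$ extends to $X^+$.

Let $\Sigma$ be the set of local systems on $X^+$ whose restriction to $X_1$ is the pullback of a local system of rank $N$ on $X$. It is absolute Hodge, by the properties recalled after Thm.~\ref{t:bbt}. It is nonextendable because the extension of $L$ is maximal. So the smallest covering $Y\to X^+$ trivialising $\Sigma$ is holomorphically convex, and we may choose a proper holomorphic map
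\[
u:Y\to\C^k .
\]
Since $\pi_1(X_1)\to\pi_1(X^+)$ is surjective, the part of $Y$ lying over $X_1$ is $M$.

An arc in $X_1$ tending to a point of $X^+\setminus X_1$ projects to an arc at infinity in $X$, around which $V$ has trivial monodromy. As $V$ is nonextendable, it must be irregular along this arc. In the notation of Lemma \ref{l:arc}, applied to $\ov X_1$,
\begin{equation}\label{e:boundary}
X^+\setminus X_1\subset D_\irr .
\end{equation}
By Thm.~\ref{t:reg}(1), the morphism $X_1\to X^+\times T$ given by the inclusion and $\tau$ is therefore proper. Its base change $M\to Y\times T$ is proper, and hence so is
\[
(u,\tau):M\to\C^k\times T .
\]
Let $q:M\to W$ be the Stein factorisation of this map. By Chow's theorem $T$ has no compact analytic subset of positive dimension. So $q$ contracts every compact connected analytic subset of $M$.

\subsection{The exhaustion function}

For each $t\in\mu_4=\{\pm1,\pm i\}$ choose a $\nabla_t$-flat frame $s_{t,1},\dots,s_{t,r}$ of $E$ on $M$. Define
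\[
F=\Bigl(u,\ \bigl(h(s_{t,j},s_{t,j'})\bigr)_{t,j,j'}\Bigr),\qquad
\varphi=|u|^2+\sum_{t\in\mu_4}\sum_{j=1}^r|s_{t,j}|_h^2,
\]
and let $\Theta=(du,\theta):TM\to\cO_M^k\oplus\End(E)$. Then $\Theta$ is holomorphic, and $\varphi$ is a real polynomial function of $F$.

\begin{lem}\label{l:levi}
The function $\varphi$ is psh. At each point, $\ker dF$, $\ker\Theta$ and the null space of the Levi form of $\varphi$ coincide.
\end{lem}

\begin{proof}
For a tangent vector $v$ put $\Psi_t(v)=t\theta(v)+\bar t\theta(v)^*$, a self-adjoint operator. If $s,s'$ are $\nabla_t$-flat then
\[
d\bigl(h(s,s')\bigr)(v)=-2h(\Psi_t(v)s,s').
\]
So $dF(v)=0$ if and only if $du(v)=0$ and $\Psi_1(v)=\Psi_i(v)=0$. This is equivalent to $\Theta(v)=0$.

Now restrict to a holomorphic disc and write $t\theta=A\,dz$ on it, with $A$ holomorphic. A $\nabla_t$-flat section satisfies $\nabla^h_zs=-As$ and $\nabla^h_{\bar z}s=-A^*s$. Taking $h$ linear in the first variable, we get $\partial_z|s|_h^2=-2h(As,s)$ and then
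\[
\partial_{\bar z}\partial_z|s|_h^2=2|As|_h^2+2|A^*s|_h^2 .
\]
The Levi form of $\varphi$ at $v$ is therefore
\[
|du(v)|^2+2\sum_{t,j}\bigl(|\theta(v)s_{t,j}|_h^2+|\theta(v)^*s_{t,j}|_h^2\bigr),
\]
which is nonnegative and vanishes exactly when $\Theta(v)=0$.
\end{proof}

\begin{lem}\label{l:proper}
The function $\varphi$ is an exhaustion of $M$.
\end{lem}

\begin{proof}
Since $u$ is proper on $Y$, it suffices to show that $\varphi$ tends to infinity at each point $y\in Y\setminus M$. Let $p\in X^+\setminus X_1$ be the image of $y$. Identify a small polydisc $U\subset X^+$ around $p$ with a neighbourhood of $y$, and pass to the Kummer cover $U'$ of \S\ref{ss:wild}. Put $\rho=\min_{i\le\ell}|z_i|$. Below, $c$ denotes positive constants.

By \eqref{e:boundary}, for every $i\le\ell$ some $a\in I_p$ has a pole along $\{z_i=0\}$. By \eqref{e:monomial} it follows that near the origin
\begin{equation}\label{e:large}
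\max_{a\in I_p}|a|\ge c/\rho .
\end{equation}

We use the Hukuhara--Turrittin theorem in several variables (\cite[Ch.~20]{Moc11}, \cite[Ch.~12]{Sab}). It says that on any sufficiently small multisector the good formal decomposition of $V_t$ is realised by a holomorphic gauge transformation, which has moderate growth together with its inverse. After shrinking, finitely many such multisectors cover $U'\setminus\{z_1\cdots z_\ell=0\}$.

Fix one of them, and let $t\in\mu_4$ and $a\in I_p$. The summand with irregular value $2ta$ has a fundamental solution equal to $e^{-2ta}$ times an invertible matrix, which has moderate growth together with its inverse. Using the estimate on $h$ in Thm.~\ref{t:moc}(1), we obtain a $\nabla_t$-flat section $s$ on the multisector such that
\[
|s|_h\ge c\,\rho^{\,b}e^{-2\re(ta)}
\]
for some constant $b$. This section is a constant linear combination of the $s_{t,j}$, so $\varphi^{1/2}$ satisfies the same bound with a different $c$.

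Now $\max_{t\in\mu_4}\bigl(-\re(ta)\bigr)\ge|a|/\sqrt2$. Taking the maximum over $t$ and $a$, and using \eqref{e:large}, gives
\[
\varphi^{1/2}\ge c\,\rho^{\,b}e^{c/\rho}
\]
on each multisector. The right-hand side tends to infinity as $\rho\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:convex}]
By Lemmas \ref{l:levi} and \ref{l:proper}, Prop.~\ref{p:stein} applies to $q:M\to W$. So $M=\wt X_N$ is holomorphically convex.

If $M$ is not Stein, it contains a compact analytic subset of positive dimension. This subset is finite over a projective subvariety of $X$, so it is projective and contains a complete curve. The normalisation of the curve gives a nonconstant morphism $g:C\to X$ such that $g^*V$ has trivial monodromy. As $C$ is complete, $g^*V$ is trivial, and so $V$ is not large.
\end{proof}

\begin{eg}
Take $X=\C$ and $V=(\cO,d+2\,dx)$, so that $\theta=dx$ and $h=1$. The morphism of Thm.~\ref{t:known} is constant, whereas $\sh_V$ is the identity. The $\nabla_t$-flat sections are the multiples of $e^{-2\re(tx)}$. For $t=\pm1$ they are bounded on the imaginary axis, which shows why $t=\pm i$ is needed in Lemma \ref{l:proper}.

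For an example without regular functions, let $X$ be the universal vector extension of an elliptic curve, which is Serre's Stein surface with $\cO(X)=\C$. Let $\omega$ be an invariant one-form that is nonzero on the subgroup $\mathbb G_a$, and put $V=(\cO,d+\omega)$. As in the proof of Prop.~\ref{p:forms}, $\omega$ has a pole of order at least two on every arc at infinity. Since $X$ has no complete curve, $V$ is nonextendable and large, $\tau$ is finite, and $\sh_V$ is an isomorphism. So the variety $T$ in Thm.~\ref{t:reg} cannot always be taken affine. Moreover every local system on $X$ extends to the ruled surface compactifying it. Thus Thm.~\ref{t:convex} applies to $X$, while the convexity statement of Thm.~\ref{t:known} does not.
\end{eg}

\end{document}
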